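\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}

\begin{document}
\title[A general reversible reaction with diffusion]{Global solutions and the singular set of the reaction-diffusion system for a general reversible reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A reversible chemical reaction between diffusing species leads, by the law of mass action, to a parabolic system whose nonlinearity may have any degree. For a general reaction and unequal diffusion coefficients, only renormalized solutions were known to exist globally, because the reaction rate was not known to be integrable. We prove that global weak solutions exist for every reversible reaction, in every dimension $n$ and for all bounded nonnegative data. If the reaction changes the number of molecules, the solution is classical and uniformly bounded. If it preserves this number, the reaction rate belongs to $L^p$ for some $p>1$, and the solution is classical outside a closed set of parabolic dimension at most $n$. This bound on the singular set extends to entropy-dissipating reaction networks of arbitrary growth. The proofs use a local entropy inequality and the failure of $u\ln u$ to be homogeneous.
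\end{abstract}
\maketitle

\section{Introduction}

When a dissipative system is not known to have smooth solutions, one can still try to measure the set where smoothness fails. The model result is the theorem of Caffarelli-Kohn-Nirenberg \cite{CKN} for the Navier-Stokes equations. Chen-Li-Wang-Wang \cite{CLWW} carried their method over to the chemotaxis-Navier-Stokes equations, whose local energy inequality contains the Boltzmann entropy of the cell density. This entropy is not homogeneous: rescaling the density produces an extra term, equal to the density times a logarithm. In \cite{CLWW} the logarithm is isolated and compensated by an arbitrarily small power of the radius, and the singular set is shown to have dimension at most one. In this article we apply that idea to the existence problem in chemical kinetics.

Let $\Omega\subset\R^n$, $n\ge1$, be a smooth bounded domain. We consider
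\begin{equation}\label{eq:RD}
\left\{\begin{array}{ll}
\partial_tu_i-d_i\Delta u_i=f_i(u)&\text{in }\Omega\times(0,\infty),\quad 1\le i\le N,\\
\nabla u_i\cdot\vec n=0&\text{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)=u_0,&
\end{array}\right.
\end{equation}
where $d_i>0$ and $u_0\in L^\infty(\Omega;[0,\infty)^N)$. For the reaction
\[
\alpha_1\mathcal A_1+\dots+\alpha_N\mathcal A_N\rightleftharpoons\beta_1\mathcal A_1+\dots+\beta_N\mathcal A_N,\qquad \alpha_i,\beta_i\in\{0\}\cup[1,\infty),
\]
the law of mass action gives
\begin{equation}\label{eq:MA}
f_i(u)=\nu_iR(u),\qquad R(u)=k_+u^\alpha-k_-u^\beta,\qquad \nu=\beta-\alpha\ne0,
\end{equation}
with $k_\pm>0$ and $u^\alpha=\prod_iu_i^{\alpha_i}$. Each reaction event changes the number of molecules by $\sigma=\sum_i\nu_i$. If $c^0\in(0,\infty)^N$ is a zero of $R$, then
\begin{equation}\label{eq:ent}
\sum_if_i(u)\ln\frac{u_i}{c_i^0}\le0\ \text{ on }(0,\infty)^N,\qquad f_i(u)\ge0\ \text{ if }u_i=0.
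\end{equation}
Condition \eqref{eq:ent} also holds for every mass action network with detailed or complex balance.

First, we recall what is known about classical solutions; see \cite{P10} for a survey. The duality method of Hollis-Martin-Pierre \cite{HMP} applies to triangular systems, such as $\mathcal A_1+\mathcal A_2\rightleftharpoons\mathcal A_3$. Quadratic systems were settled in all dimensions by Caputo-Goudon-Vasseur \cite{CGV}, Souplet \cite{S} and Fellner-Morgan-Tang \cite{FMT}. Higher degrees can be treated when the $d_i$ are close to each other \cite{CDF,FL}. In general, control of mass alone does not prevent blow-up \cite{PS}. Already for $a\mathcal A_1+b\mathcal A_2\rightleftharpoons c\mathcal A_3$ with $1<c\le a+b$, the results of \cite{L,FL} need additional conditions on the diffusion coefficients, the exponents or the dimension.

Second, weak solutions exist if the nonlinearities are a priori bounded in $L^1$ and mass is controlled \cite{P03}. This covers quadratic systems \cite{DFPV}. Fischer constructed global renormalized solutions under \eqref{eq:ent} and proved weak-strong uniqueness for them \cite{F15,F17}. His notion is designed to avoid the integrability of $f(u)$. To the best of our knowledge, the existence of global weak solutions to \eqref{eq:RD}--\eqref{eq:MA} in the following usual sense, left open in \cite{P10,F15}, has remained unresolved.

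\begin{definition}
A nonnegative $u\in C([0,\infty);L^1(\Omega))^N$ is a global weak solution of \eqref{eq:RD} if $f(u)\in L^1(\Omega\times(0,T))^N$ for every $T>0$ and
\[
u_i(t)=e^{td_i\Delta}u_{0,i}+\int_0^te^{(t-s)d_i\Delta}f_i(u(s))\,ds,
\]
where $e^{t\Delta}$ is the Neumann heat semigroup.
\end{definition}

Let $\mathcal P^s$ denote the parabolic Hausdorff measure. Our main result is the following.

\begin{theorem}\label{thm:main}
For all $n,N,\alpha,\beta,k_\pm,d_i$ and $u_0$ as above, problem \eqref{eq:RD}--\eqref{eq:MA} has a global weak solution. More precisely:

(i) If $\sigma\ne0$, the classical solution is global and $\sup_{t>0}\|u(t)\|_{L^\infty(\Omega)}<\infty$.

(ii) If $\sigma=0$, there are $p>1$ and a global weak solution such that
\[
R(u)\in L^p(\Omega\times(0,T)),\qquad \partial_tu,\ \nabla^2u\in L^p(\Omega\times(t_1,T))\qquad\text{for all }0<t_1<T.
\]
It is classical outside a closed set $\mathcal S\subset\overline\Omega\times(0,\infty)$ with $\mathcal P^{n+\delta_0}(\mathcal S)=0$ for all $\delta_0>0$.
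\end{theorem}

\begin{remark}
Part (i) includes $\mathrm N_2+3\mathrm H_2\rightleftharpoons2\mathrm{NH}_3$, and $a\mathcal A_1+b\mathcal A_2\rightleftharpoons c\mathcal A_3$ whenever $c\neq a+b$. Here the logarithm isolated in \cite{CLWW} is a gain. At amplitude $U$ it contributes $\sigma R\ln U$ to the entropy balance, and this gives a one-sided bound for $R$. When $\sigma=0$ this term disappears. We then prove an $\eps$-regularity theorem and, as in \cite{CLWW}, absorb the remaining logarithms by a small power. We do not know whether $\mathcal S$ can be nonempty in (ii).
\end{remark}

The bound on the singular set holds for general networks. Let $f$ be locally Lipschitz on $[0,\infty)^N$ and satisfy \eqref{eq:ent}. Let $G\ge0$ be locally Lipschitz with $|f|\le C(1+G)$. We denote by $u^j$ the solution of \eqref{eq:RD} with nonlinearity and data
\begin{equation}\label{eq:approx}
f^j=\frac{f}{1+G/j},\qquad u_{0,i}^j=u_{0,i}+\frac1j .
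\end{equation}
For $G=|f|$ this is the truncation from which renormalized solutions are obtained in \cite{F15}. Put
\[
h(s|c)=s\ln\frac sc-s+c,\qquad h(u|c)=\sum_ih(u_i|c_i),\qquad M=\sum_iu_i .
\]
Then $u=u^j$ satisfies the local entropy identity
\begin{equation}\label{eq:LE}
\sum_i(\partial_t-d_i\Delta)h(u_i|c_i^0)=-\D,\qquad
\D=\sum_id_i\frac{|\nabla u_i|^2}{u_i}-\sum_if_i^j(u)\ln\frac{u_i}{c_i^0}\ge0 .
\end{equation}
Along a subsequence, $u^j$ converges a.e.\ to some $u$, and $\D\,dxdt$ converges weakly to a finite measure $\mathfrak m$ (Lemma \ref{lem:approx}). A point of $\overline\Omega\times(0,\infty)$ is called \emph{regular} if this subsequence is uniformly bounded near it. Near such a point $u$ is a classical solution, including the boundary condition. The remaining points form a closed set $\mathcal S$. We write $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$ for $z=(x,t)$, and $Q_r=Q_r(0)$.

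\begin{theorem}\label{thm:pr}
Let $0<\delta_0\le1$. If $\limsup_{r\to0}r^{-n-\delta_0}\mathfrak m(Q_r(z_0))<\infty$, then $z_0$ is a regular point.
\end{theorem}

\begin{corollary}\label{cor:H}
For every locally Lipschitz $f$ satisfying \eqref{eq:ent} and every $\delta_0>0$, we have $\mathcal P^{n+\delta_0}(\mathcal S)=0$.
\end{corollary}

\begin{remark}
No growth condition is imposed on $f$. Earlier bounds on the singular set concern quadratic systems \cite{GV}, or bounded solutions of cross-diffusion systems \cite{BRZ}. For networks with several reactions we do not claim that $f(u)$ is integrable.
\end{remark}

These results rest on two regularity criteria. To include boundary points, we state them for a time-independent metric $g$ on $B_1$ with $\Lambda^{-1}I\le g\le\Lambda I$ and Lipschitz constant at most $\Lambda$. Gradients, $\Delta$ and volumes refer to $g$, and solutions belong to $W^{2,1}_q(Q_1)$ for all $q<\infty$. Put $\Phi(s)=s\ln(e+s)$.

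The first criterion concerns a general system
\begin{equation}\label{eq:Y}
\partial_tY_i-d_i\Delta Y_i=F_i\quad\text{in }Q_1 .
\end{equation}
Let $\HH$ be a $C^2$ function on an open set containin the range of $Y$ and the closed unit ball, and let $q_Y(\zeta)=\sum_{i,l}d_i\partial_{il}\HH(Y)\zeta_i\zeta_l$. We call $\HH$ a \emph{$\Lambda$-entropy} if $\HH(0)=0$, $\nabla\HH(0)=0$, and
\begin{gather}
\Lambda^{-1}I\le\nabla^2\HH\le\Lambda I,\quad q_Y(\zeta)\ge\Lambda^{-1}|\zeta|^2\ \text{ for }|Y|\le1;\qquad \HH\ge\Lambda^{-1}\ \text{ for }|Y|\ge1;\label{eq:E1}\\
\sum_i|\partial_i\HH(Y)\zeta_i|^2\le\Lambda\,\Phi(\HH(Y))\,q_Y(\zeta)\quad\text{for all }Y,\zeta.\label{eq:E2}
\end{gather}

The second concerns one reaction of arbitrary speed:
\begin{equation}\label{eq:one}
\partial_tu_i-d_i\Delta u_i=\nu_iR\ \text{ in }Q_1,\qquad R=K(z,u)A(u),\qquad A(u)=A_0-\sum_i\nu_i\ln u_i .
\end{equation}
Here all $\nu_i\ne0$ and $K>0$. In the variables $y_i=\ln u_i$ we assume
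\begin{equation}\label{eq:K}
|\partial_z\ln K|+|\partial_y\ln K|+|\partial_y^2\ln K|+|\partial_z\partial_y\ln K|\le\Lambda .
\end{equation}
The sizes of $K$ and $A_0$ are unrestricted. Hence this class is invariant under $u\mapsto u/m$, $m>0$, and under parabolic rescaling from any $Q_r(z)\subset Q_1$ to $Q_1$. An \emph{equilibrium} is a zero $c$ of $A$. We put $m(c)=\min_ic_i$ and take square roots componentwise.

\begin{theorem}\label{thm:eps}
There are positive constants $\eps_1,\eps_2,\gamma,C$, depending only on $n,N,d_i,\Lambda$ and, in (ii), on $\nu$, with the following properties. H\"older norms are parabolic.

(i) Let $Y$ solve \eqref{eq:Y} and let $\HH$ be a $\Lambda$-entropy. Suppose that $\nabla\HH(Y)\cdot F\le\lambda$ in $Q_1$, and $|F|\le\lambda$ wherever $|Y|\le1$, for a constant $\lambda\ge0$. If $\eta:=\lambda+\fint_{Q_1}\Phi(\HH(Y))\le\eps_1$, then
\[
\|Y\|_{C^{1/2}(Q_{1/2})}\le C\sqrt\eta .
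\]

(ii) Let $u>0$ solve \eqref{eq:one}--\eqref{eq:K}, and let $c$ be an equilibrium with $m(c)=1$. If $\eta:=\fint_{Q_1}\Phi(h(u|c))\le\eps_2$, then
\[
\sup_{Q_{1/2}}|\sqrt u-\sqrt c|\le C\eta^{\frac1{n+4}}\le\frac12,\qquad[\sqrt u\,]_{C^\gamma(Q_{1/2})}\le C .
\]
\end{theorem}

The proof uses the compactness method of \cite{GG,Lin}, with truncated and glued entropies in the spirit of \cite{F17,BRZ}. Estimates that are uniform in a large reaction coefficient, as in (ii), appear for the Ginzburg-Landau heat flow in \cite{CS}, and for chemotaxis with consumption in the recent work of Shi-Wang-Yang \cite{SWY}.

Section 2 proves Theorem \ref{thm:main}, assuming Theorem \ref{thm:eps} and Corollary \ref{cor:H}; part (i) needs neither of them. Section 3 derives Theorem \ref{thm:pr} and Corollary \ref{cor:H} from Theorem \ref{thm:eps}, which is proved in Section 4. Standard lemmas are collected in the appendix.

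Constants $C$ never depend on $j$, and $a\simeq b$ means $C^{-1}b\le a\le Cb$. In local arguments we extend solutions evenly across $\partial\Omega$ in boundary normal coordinates. Finitely many charts then cover $\overline\Omega$. In each of them the extension solves the same system for a Lipschitz metric, so cylinders may cross the boundary.

\section{Proof of Theorem \ref{thm:main}}

Fix an integer $\kappa\ge\max(\sum\alpha_i,\sum\beta_i)$ and take $G=(1+\sum_iu_i)^\kappa$ in \eqref{eq:approx}. In this section $u$ stands for $u^j$, and $R$ for the truncated rate $R(u^j)/(1+G/j)$. Thus $|R|\le C(1+M)^\kappa$. By Lemma \ref{lem:approx}, $u$ is uniformly bounded on a time interval $[0,4\tau]$, and $\sup_t\int_\Omega M\ln(2+M)\le C$.

\medskip
{\bf Step I: The case $\sigma\ne0$.}
After exchanging the two sides of the reaction, we may assume $\sigma<0$. Fix $l$ with $\nu_l<0$, and fix $p>2+\kappa(n+2)/2$. For $T>4\tau$ let
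\[
\NN=\sup\Big\{s^p\,\big|\{M>s\}\cap(\Omega\times(t-\tau,t))\big|:\ s>0,\ \tau\le t\le T\Big\}<\infty .
\]
We claim that $\NN\le C$, independently of $T$. Choose $s=U$ and $t=t_0$ at which this expression is at least $\NN/2$. Let $U_0\ge e$ be a large constant exceeding the bound of $M$ on $[0,4\tau]$. If $U\le U_0$, then $\NN\le2\tau|\Omega|U_0^p$. So let $U>U_0$, which forces $t_0>4\tau$.

We split the entropy at amplitude $U$:
\[
h(u_i|c^0_i)=g_i+Lu_i+c^0_i,\qquad g_i=u_i\ln\frac{u_i}{c_i^0U}-u_i,\qquad L=\ln U .
\]
Then \eqref{eq:LE} reads $L|\sigma|R=\D+\sum_i(\partial_t-d_i\Delta)g_i$. Since $\D\ge0$ and $\nu_l<0$,
\begin{equation}\label{eq:onesided}
(\partial_t-d_l\Delta)u_l\le\frac{\nu_l}{L|\sigma|}\sum_i(\partial_t-d_i\Delta)g_i .
\end{equation}

Call a function on $\Omega\times J$, $|J|\le3\tau$, \emph{controlled} if it is a sum $v_1+v_2$ with
\[
\|v_1\|_{L^{p-1}}^{p-1}\le\frac{C\NN}{UL^{p-1}},\qquad
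\|v_2\|_{L^{p+1}}^{p+1}\le\frac{C\NN U}{L^{p+1}}+C .
\]
This property is preserved by sums, by domination in absolute value, and by the operators $\mathcal T$ of Lemma \ref{lem:dual}. Functions bounded by $C$ are controlled.

On $\Omega\times(t_0-3\tau,t_0)$ we have $|\{M>s\}|\le3\NN s^{-p}$ for all $s>0$. Moreover $|g_i|\le CM(1+|\ln(M/U)|)$. Integration of the distribution function gives
\[
\int_{\{M>U\}}|g_i|^{p-1}\le C\NN U^{-1},\qquad\int_{\{M\le U\}}|g_i|^{p+1}\le C\NN U .
\]
Thus $g_i/L$ is controlled on $(t_0-3\tau,t_0)$. The $L^1(\Omega)$ norms of $u_i$ and $g_i/L$ are bounded at all times. By \eqref{eq:onesided} and Lemma \ref{lem:dual}, started at $t_0-3\tau$,
\[
0\le u_l\le C+\frac CL\sum_i|\mathcal T_{d_l,d_i}g_i|\qquad\text{on }\Omega\times(t_0-2\tau,t_0).
\]
So $u_l$ is controlled there. For every $i$ we have $(\partial_t-d_i\Delta)u_i=\frac{\nu_i}{\nu_l}(\partial_t-d_l\Delta)u_l$. Lemma \ref{lem:dual}, started at $t_0-2\tau$, now shows that $M$ is controlled on $(t_0-\tau,t_0)$. By Chebyshev's inequality,
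\[
\tfrac12\NN U^{-p}\le\big|\{M>U\}\cap(\Omega\times(t_0-\tau,t_0))\big|\le C\NN U^{-p}L^{1-p}+CU^{-p-1}.
\]
The constant does not depend on $U_0$. For large $U_0$ the first term on the right is absorbed, and the claim follows.

Consequently $R$ is bounded in $L^q(\Omega\times(t-\tau,t))$, uniformly in $t$, with $q=(p-1)/\kappa>(n+2)/2$. Duhamel's formula on $(t-\tau,t)$ and the $L^1$ bound give $\|u^j(t)\|_{L^\infty}\le C$ for all $t$ and $j$. Letting $j\to\infty$ proves (i).

\medskip
{\bf Step II: A weighted dissipation estimate when $\sigma=0$.}
A species with $\nu_i=0$ solves the heat equation and is bounded. For $t\ge\tau$ its logarithm is Lipschitz in $(x,t)$, uniformly in $j$; if $u_{0,i}=0$, it is just the constant $1/j$. From now on we treat these species as coefficients and omit them from $u$, $M$, $h$ and $\D$. With $A_0=\ln(k_+/k_-)$ we have $R=KA$, where
\[
K=\frac1{1+G/j}\int_0^1(k_+u^\alpha)^s(k_-u^\beta)^{1-s}\,ds .
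\]
This is a quotient of positive superpositions of monomials with bounded exponents. Hence \eqref{eq:K} holds for $t\ge\tau$, uniformly in $j$. Also $\D=\sum_id_i|\nabla u_i|^2/u_i+RA$. Since $A$ vanishes at every equilibrium, \eqref{eq:LE} holds with the same $\D$ when $c^0$ is replaced by any equilibrium.

For $0<\eps<1$ put
\[
\Psi(u)=M^\eps\sum_iu_i\ln\frac{u_i}{c_i^0M}+\frac1\eps M^{1+\eps}.
\]
Since $\sigma=0$, we have $\nu\cdot\nabla\Psi=-M^\eps A$. Using $\sqrt{u_iu_l}\,|\ln(u_i/M)|\le CM$, we compute
\[
\partial_{il}\Psi=M^\eps\Big(\frac{\delta_{il}}{u_i}+\frac{O(\eps)}{\sqrt{u_iu_l}}\Big).
\]
Fix $\eps$ so small that $\Psi\ge0$ and $\sum d_i\partial_{il}\Psi\,\zeta_i\zeta_l\ge\frac12M^\eps\sum d_i\zeta_i^2/u_i$. Then $\frac d{dt}\int_\Omega\Psi(u)\le-\frac12\int_\Omega M^\eps\D$, and so
\begin{equation}\label{eq:weight}
\int_0^\infty\!\!\int_\Omega M^\eps\D\le C .
\end{equation}

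\medskip
{\bf Step III: The reaction rate near an equilibrium.}

\begin{proposition}\label{prop:R}
There is $\delta_1>0$ with the following property. If $u>0$ solves \eqref{eq:one}--\eqref{eq:K}, $c$ is an equilibrium with $m(c)=1$, and $h(u|c)\le\delta\le\delta_1$ in $Q_1$, then $\int_{Q_{1/4}}R^2\le C$.
\end{proposition}

\begin{proof}
Let $w=\sqrt u$. By \eqref{eq:h}, $|w-\sqrt c|\le\sqrt\delta$. So $w_i\ge\frac12$ and $|A|\le C\sqrt\delta$. Testing the entropy identity with a cut-off function gives $\int_{Q_{1/2}}(|\nabla w|^2+KA^2)\le C$. We have
\[
\partial_tw_i-d_i\Delta w_i=d_i\frac{|\nabla w_i|^2}{w_i}+\frac{\nu_i}{2w_i}R .
\]
Taking an index with $c_i=1$, we get $|R|\le C(|w_t|+|\Delta w|+|\nabla w|^2)$.

Regard $P=KA^2/8$ as a function of $(x,t,w)$. By \eqref{eq:K},
\[
P_{w_i}=-\frac{\nu_i}{2w_i}R+O(\sqrt\delta|R|),\qquad P_{ww}\ge-C|R|\,I,\qquad|P_w|+|P_{wx}|\le C|R|,\qquad|P_t|\le CP .
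\]
Therefore, with $D=\operatorname{diag}(d_i)$,
\begin{equation}\label{eq:w}
w_t-D\Delta w+P_w=O(|\nabla w|^2+\sqrt\delta|R|).
\end{equation}
Let $\zeta\in C_c^\infty(Q_{1/2})$, $0\le\zeta\le1$, with $\zeta=1$ on $Q_{1/4}$. Put
\[
X^2=\int\zeta^4(|w_t|^2+|\Delta w|^2),\qquad Z^2=\int\zeta^4|\nabla w|^4 .
\]
Then $\|\zeta^2R\|_2\le C(X+Z)$. We multiply \eqref{eq:w} by $\zeta^4(w_t-\Delta w)$. Integration by parts yields
\begin{align*}
\int\zeta^4(w_t-D\Delta w)\cdot(w_t-\Delta w)&\ge C^{-1}X^2-C(X+1),\\
\int\zeta^4P_w\cdot w_t&=-\int(P\,\partial_t\zeta^4+\zeta^4P_t)\ge-C,\\
-\int\zeta^4P_w\cdot\Delta w&\ge-C\int|R|(\zeta^4|\nabla w|^2+\zeta^3|\nabla w|)\ge-C(X+Z)(Z+1).
\end{align*}
The right side of \eqref{eq:w} contributes at most $C(Z+\sqrt\delta X)X$. Hence $X\le C(Z+1)$ for small $\delta$.

On the other hand, write $\nabla w=\nabla(w-\sqrt c)$ in one factor of $Z^2$ and integrate by parts. This gives $Z^2\le C\sqrt\delta\,Z(\|\zeta^2\nabla^2w\|_2+1)$. The elliptic $H^2$ estimate for $\zeta^2(w-\sqrt c)$ gives $\|\zeta^2\nabla^2w\|_2\le C(X+1)$. So $Z\le C\sqrt\delta(X+1)$, and $X+Z\le C$ when $\delta_1$ is small.
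\end{proof}

{\bf Step IV: A stopping radius.}
We choose constants in the following order: $\delta\le\delta_1$ small, $a_1\le1$ small, and $U_0$ large. Let
\[
\mathcal G=\big\{z\in\overline\Omega\times[2\tau,T]:\ M\ge U_0,\ \ |A|\le a_1,\ \ \min_iu_i\ge M^{-\kappa}\big\}.
\]
For $z\in\mathcal G$ put $U=M(z)$. Let $c$ be the equilibrium obtained from $u(z)$ by multiplying a smallest component $u_l(z)$ by $e^{A(u(z))/\nu_l}$. Set $m=m(c)$ and $H=h(u|c)/m$. For small $a_1$,
\[
m\ge\tfrac12U^{-\kappa},\qquad H(z)\le\delta/4,\qquad U/2\le M\le2U\ \text{ on }\{H\le4\delta\}.
\]
Fix $r_0$ so that each $Q_{8r_0}(z)$ lies in a chart and in $\{t\ge\tau\}$. Let $r=r(z)$ be the largest $r\le r_0$ for which $H\le\delta$ on $Q_r(z)$. If $r=r_0$, the $L^1$ bound gives $U\le C$. Thus $r<r_0$ when $U_0$ is large, and $H=\delta$ somewhere on $\overline{Q_r(z)}$. Proposition \ref{prop:R}, after rescaling, gives
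\begin{equation}\label{eq:upper}
\int_{Q_{r/4}(z)}|R|\le Cmr^n .
\end{equation}
We claim that
\begin{equation}\label{eq:lower}
\int_{Q_{8r}(z)}M^\eps\D\ge U^{\eps/2}mr^n .
\end{equation}

Suppose not. Rescale space and time so that $Q_{8r}(z)$ becomes $Q_1$, and put $\tilde\D=(8r)^2\D/m$. Then
\begin{equation}\label{eq:small}
\int_{Q_1}M^\eps\tilde\D\le U^{\eps/2},\qquad\int_{Q_1\cap\{H\le4\delta\}}\tilde\D\le CU^{-\eps/2}.
\end{equation}
Let $\Theta$ be smooth and nondecreasing, with $\Theta(s)=s$ for $s\le2\delta$ and $\Theta$ constant for $s\ge4\delta$. By the entropy identity and \eqref{eq:h}, we have $\partial_t\Theta(H)=\dv X+Z$, where
\[
|\nabla\Theta(H)|^2+|X|^2+|Z|\le C_\delta\,\tilde\D\,1_{\{H\le4\delta\}} .
\]
Lemma \ref{lem:poin} shows that the weighted mean $b(t)$ of $\Theta(H)$ satisfies
\begin{equation}\label{eq:const}
\osc b+\int_{Q_1}|\Theta(H)-b(0)|\le C_\delta U^{-\eps/4}.
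\end{equation}
Since $H\le\delta$ on $Q_{1/8}$, we have $b(0)\le\delta$. So $b(t)\le\frac32\delta$ for all $t$. Therefore $\{H\le2\delta\}$ occupies a fixed fraction of $B_1$ at every time.

We next show that $\Phi(H)$ has small mean. With $w=\sqrt u$ and $w^*=\sqrt c$, put
\[
\rho=\frac{|w-w^*|}{\sqrt m},\qquad\omega=\frac{\big||w|^\eps w-|w^*|^\eps w^*\big|}{\sqrt m}.
\]
Then $\omega^2\simeq(M+U)^\eps\rho^2$ and $|\nabla\omega|^2\le CM^\eps\tilde\D$. On $\{H\le2\delta\}$ we have $\omega\le\omega_0:=C_1(\delta U^\eps)^{1/2}$, with $C_1$ independent of $\delta$. Poincar\'e's inequality on time slices and \eqref{eq:small} give
\[
\int_{Q_1}(\omega-\omega_0)_+^2\le CU^{\eps/2}.
\]
Where $\omega\le2\omega_0$, we have $\rho^2\le C\delta$ and hence $\Phi(H)\le C\delta$. Elsewhere, \eqref{eq:h} and $m\ge\frac12U^{-\kappa}$ give
\[
\Phi(H)\le C\rho^2\ln^2(M+U)\le C\rho^2(M+U)^{\eps/4}\le CU^{-3\eps/4}(\omega-\omega_0)_+^2 .
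\]
Thus $\fint_{Q_1}\Phi(H)\le C\delta+CU^{-\eps/4}$, with $C$ independent of $\delta$. This is at most $\eps_2$ if $\delta$ is small and $U_0$ is large.

Theorem \ref{thm:eps}(ii), applied to $u/m$, now bounds $H$ in $C^\gamma(Q_{1/2})$. Together with \eqref{eq:const}, this gives $|\Theta(H)-b(0)|\le\delta/4$ on $\overline{Q_{1/8}}$ for large $U_0$. But on $\overline{Q_{1/8}}$ the function $\Theta(H)=H$ takes both the value $\delta$ and a value at most $\delta/4$. This contradiction proves \eqref{eq:lower}.

\medskip
{\bf Step V: Covering argument.}
For integers $a\ge1$ and $b\ge0$, let $\mathcal G_{a,b}$ be the set of $z\in\mathcal G$ with
\[
2^a\le M(z)<2^{a+1},\qquad 2^{-b-1}r_0<r(z)\le2^{-b}r_0 .
\]
In each chart, choose a maximal family of points $z_i\in\mathcal G_{a,b}$ with mutual parabolic distances at least $2^{-b}r_0/8$. Write $r_i,m_i$ for the corresponding values of $r,m$. The cylinders $Q_{r_i/4}(z_i)$ cover $\mathcal G_{a,b}$, and the cylinders $Q_{8r_i}(z_i)$ have bounded overlap. By \eqref{eq:lower} and \eqref{eq:weight}, $\sum_im_ir_i^n\le C2^{-a\eps/2}$. Using \eqref{eq:upper} and $m_i\ge C^{-1}2^{-\kappa a}$, we obtain
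\[
\int_{\mathcal G_{a,b}}|R|\le C2^{-a\eps/2},\qquad|\mathcal G_{a,b}|\le C\sum_ir_i^{n+2}\le C4^{-b}2^{\kappa a}.
\]
We use the first bound for $b\le(\kappa+1)a$. For larger $b$ we use the second, together with $|R|\le C2^{\kappa a}$. It follows that $\sum_b\int_{\mathcal G_{a,b}}|R|\le Ca2^{-a\eps/2}$. With $p=1+\eps/(4\kappa)$,
\[
\int_{\mathcal G}|R|^p\le C\sum_aa2^{-a\eps/4}\le C .
\]

It remains to consider points outside $\mathcal G$. If $t\le2\tau$ or $M<U_0$, then $|R|\le C$. If $M\ge U_0$ and $|A|>a_1$, then $|R|\le\D/a_1$, so $|R|^p\le CM^\eps\D$. Finally, let $M\ge U_0$, $|A|\le a_1$ and $\min_iu_i<M^{-\kappa}$. The two monomials in $R$ are then comparable. One of them contains the smallest species with exponent at least one, so again $|R|\le C$.

Hence $R$ is bounded in $L^p(\Omega\times(0,T))$, uniformly in $j$. Since $u^j$ converges a.e., the rates converge in $L^1$, and we can pass to the limit in Duhamel's formula. Maximal regularity \cite{Lam} gives the bounds on $\partial_tu$ and $\nabla^2u$. Corollary \ref{cor:H} gives the statement on $\mathcal S$. The proof of Theorem \ref{thm:main} is complete. \qed

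\section{Proof of Theorem \ref{thm:pr} and Corollary \ref{cor:H}}

Here $u$ is the limit of $u^j$, and $M^j,\D^j$ are the quantities associated with $u^j$. Cylinders are centred at $z_0$. By hypothesis, for all small $r$ and $j\ge j(r)$,
\begin{equation}\label{eq:morrey}
\int_{Q_r}\D^j\le Cr^{n+\delta_0}.
\end{equation}

{\bf Step I: The approximate limit at $z_0$.}
Let $\Theta(u)$ be either $\ln(1+h(u|c^0))$ or a function in $C_c^\infty(\R^N)$. By \eqref{eq:LE} and \eqref{eq:h} in the first case, and by the chain rule in the second,
\[
\partial_t\Theta(u^j)=\dv X+Z,\qquad|\nabla\Theta(u^j)|^2+|X|^2+|Z|\le C(1+\D^j).
\]
Lemma \ref{lem:poin}, rescaled to $Q_r$, and \eqref{eq:morrey} give weighted spatial means $b_r^j(t)$ with
\begin{equation}\label{eq:camp}
\osc b^j_r+\fint_{Q_r}|\Theta(u^j)-b_r^j(t_0)|\le Cr^{\delta_0/2}.
\end{equation}
Letting $j\to\infty$, we see that the mean oscillation of $\Theta(u)$ on $Q_r$ is at most $Cr^{\delta_0/2}$. Summing over dyadic radii, we conclude that $z_0$ is a Lebesgue point of $\Theta(u)$.

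The first choice of $\Theta$ gives $M_0$ such that $M\le M_0$ on half of $Q_r$ for all small $r$. Now take $\Theta=\varphi$ and $\Theta=u_i\varphi$, where $\varphi=1$ on $\{u\ge0:M\le M_0\}$. The Lebesgue value of $\varphi(u)$ must be $1$, and we find $\bar u\in[0,\infty)^N$ with
\begin{equation}\label{eq:aplim}
\fint_{Q_r}\min(1,|u-\bar u|^2)\to0\qquad\text{as }r\to0 .
\end{equation}

For the first choice of $\Theta$, \eqref{eq:camp} also gives $b_r^j(t)\le C$ for all $t$, once $r$ is small and $j$ is large. Hence there is $M_1\ge1$ such that $\{M^j\le M_1\}$ occupies a fixed fraction of $B_r$ at every time. Poincar\'e's inequality for $(\sqrt{M^j}-\sqrt{M_1})_+$ yields
\[
\fint_{Q_r}M^j\,1_{\{M^j\ge4M_1\}}\le Cr^{\delta_0}.
\]
The power $r^{\delta_0}$ absorbs logarithms. Indeed, we split at $M^j=r^{-n(n+3)}$ and use the $L^{1+2/n}$ bound of Lemma \ref{lem:approx} above this level:
\begin{equation}\label{eq:tail}
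\fint_{Q_r}M^j(\ln M^j)^2\,1_{\{M^j\ge4M_1\}}\le Cr^{\delta_0}\ln^2\frac1r+Cr .
\end{equation}

{\bf Step II: An entropy centred at $\bar u$.}
Let $\xi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $\Sigma$ put $\xi(M)=\xi_0(\ln M/\ln\Sigma)$, with $\xi=1$ for $M\le\Sigma$. Define
\[
\HH=\xi(M)\sum_ih(u_i+1|\bar u_i+1)+(1-\xi(M))\,h(u|c^0).
\]
We check that this is a $\Lambda$-entropy in the variable $Y=2(u-\bar u)$, for some $\Lambda$. Condition \eqref{eq:E1} is clear. Let
\[
\chi_i=h(u_i+1|\bar u_i+1)-h(u_i|c_i^0),\qquad a_i=\frac\xi{u_i+1}+\frac{1-\xi}{u_i}.
\]
For $u>0$, the Hessian in $u$ is
\[
\partial_{il}\HH=a_i\delta_{il}+\xi'(\chi_i'+\chi_l')+\xi''\sum_k\chi_k .
\]
We have $|\chi_i|\le C(1+u_i)$ and $|\chi_i'|\le C+u_i^{-1/2}$. Since $|\xi_0'|^2\le C(1-\xi_0)$, we also have
\[
|\xi'|\le\frac{C\sqrt{1-\xi}}{M\ln\Sigma},\qquad|\xi''|\le\frac C{M^2\ln\Sigma}.
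\]
Moreover $a_i\ge1/(1+M)$ and $a_i\ge(1-\xi)/u_i$. So the last two terms of the Hessian are $O(\sqrt{a_ia_l}/\ln\Sigma)$. Fix $\Sigma$ so large that
\[
\sum d_i\partial_{il}\HH\,\zeta_i\zeta_l\ge\frac12\sum d_ia_i\zeta_i^2 .
\]
Condition \eqref{eq:E2} now follows from $|\partial_i\HH|^2\le C\Phi(\HH)a_i$. This inequality is a consequence of \eqref{eq:h} when $M\le\Sigma$ or $M\ge\Sigma^2$. In the remaining range it follows from $\HH\ge C^{-1}$ and $|\partial_i\HH|\le C+(1-\xi)|\ln u_i|$.

Finally, $\partial_i\HH-(1-\xi)\ln(u_i/c_i^0)$ is bounded and vanishes for $M\ge\Sigma^2$. By \eqref{eq:ent}, $\nabla\HH\cdot f^j\le C$ everywhere.

\medskip
{\bf Step III: Conclusion.}
We have $\Phi(\HH)\le C\min(1,|u-\bar u|^2)$ for $M\le4M_1$, and $\Phi(\HH)\le CM(\ln M)^2$ otherwise. By \eqref{eq:aplim} and \eqref{eq:tail},
\[
\lim_{r\to0}\ \limsup_{j\to\infty}\fint_{Q_r}\Phi(\HH(u^j))=0 .
\]
After rescaling $Q_r$ to $Q_1$, Theorem \ref{thm:eps}(i) applies with $\lambda=Cr^2$, for a fixed small $r$ and all large $j$. Thus $u^j$ is uniformly bounded on $Q_{r/2}$. This proves Theorem \ref{thm:pr}. \qed

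\medskip
{\bf Proof of Corollary \ref{cor:H}.}
We may assume $\delta_0\le1$ and work in one chart. Fix $B>0$. By Theorem \ref{thm:pr}, each $z\in\mathcal S$ is the centre of arbitrarily small cylinders with $\mathfrak m(Q_r(z))\ge Br^{n+\delta_0}$. Vitali's lemma gives disjoint cylinders $Q_{r_i}(z_i)$ of this kind, with radii as small as we wish, such that the $Q_{5r_i}(z_i)$ cover $\mathcal S$. Since $\mathfrak m$ is finite, $\sum_i(5r_i)^{n+\delta_0}\le C/B$. Now let $B\to\infty$. \qed

\section{Proof of Theorem \ref{thm:eps}}

We begin with a Caccioppoli inequality. Write $q(\nabla Y)=\sum d_i\partial_{il}\HH\,\nabla Y_i\cdot\nabla Y_l$ and $\psi=(\HH/\ln(e+\HH))^{1/2}$.

\begin{lemma}\label{lem:cacc}
Let $Y$ solve \eqref{eq:Y}, and let $\HH\ge0$ satisfy $q_Y\ge0$ and \eqref{eq:E2}. Suppose that $\nabla\HH\cdot F\le\lambda-\mathcal R$ with $\lambda,\mathcal R\ge0$, and that $\lambda+\fint_{Q_1}\Phi(\HH)\le\eta$. Then, for every $s>0$,
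\[
\int_{Q_{1/2}}\big(q(\nabla Y)+\mathcal R\big)+\|\psi\|_{L^{2+4/n}(Q_{1/2})}^2\le C\eta,\qquad\int_{Q_{1/2}\cap\{\HH\ge s\}}\Phi(\HH)\le C_s\eta^{1+2/n}.
\]
\end{lemma}

\begin{proof}
We have
\[
\partial_t\HH+q(\nabla Y)+\mathcal R\le\dv\sum_id_i\partial_i\HH\nabla Y_i+\lambda .
\]
By \eqref{eq:E2}, the flux is at most $C(\Phi(\HH)q(\nabla Y))^{1/2}$. Testing with the square of a cut-off function gives
\[
\sup_{|t|<1/4}\int_{B_{1/2}}\HH+\int_{Q_{1/2}}(q(\nabla Y)+\mathcal R)\le C\eta .
\]
Again by \eqref{eq:E2}, $|\nabla\psi|^2\le Cq(\nabla Y)$. Since $\psi^2\le\HH$, the parabolic Sobolev inequality bounds $\psi$. Finally, $\Phi(\HH)\le C_s\psi^{2+4/n}$ where $\HH\ge s$.
\end{proof}

Fix $\xi\in C_c^\infty(\{|Y|<1\})$ with $0\le\xi\le1$ and $\xi=1$ for $|Y|\le\frac12$. We use the following consequence of interior regularity for the heat equation with a Lipschitz metric. If $y$ solves such an equation and is bounded in $L^2(Q_{1/2})$, then
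\begin{equation}\label{eq:cal}
|y(0)|\le C,\qquad|y-y(0)|\le C\theta\ \text{ on }Q_\theta,\quad\theta\le\tfrac14 .
\end{equation}
In the compactness arguments below we pass to subsequences, along which the metrics converge uniformly.

\medskip
{\bf Step I: Decay of the excess in case (i).}
For $|a|\le a_0$, with $a_0\le\frac14$ small, put
\[
\HH_a(Y)=\HH(Y)-\xi(Y)\big(\HH(a)+\nabla\HH(a)\cdot(Y-a)\big).
\]
The subtracted term is $O(|a|)$ in $C^2$. So for $|Y|\le1$ we have $\HH_a\simeq|Y-a|^2$ and $|\nabla\HH_a|\le C|Y-a|$, and the form $q$ of $\HH_a$ is uniformly positive. For $|Y|\ge\frac12$ we have $\HH_a\simeq\HH\ge C^{-1}$. Thus $\HH_a$ satisfies \eqref{eq:E2} with a larger constant, and $\nabla\HH_a\cdot F\le C\lambda$. Let $E(r,a)=\fint_{Q_r}\Phi(\HH_a(Y))$.

We claim that there are $\theta\in(0,\frac14)$, $\eps'>0$ and $C_0$ such that, for $|a|\le a_0/2$ and $\eta>0$,
\begin{equation}\label{eq:dec1}
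E(1,a)+\lambda\le\eta\le\eps'\quad\Longrightarrow\quad E(\theta,a')+\theta^2\lambda\le\theta\eta\ \text{ for some }|a'-a|\le C_0\sqrt\eta .
\end{equation}
The constants $\theta$ and $C_0$ are fixed below in terms of $n,N,d_i,\Lambda$. Suppose that \eqref{eq:dec1} fails along a sequence with $\eta\to0$; we omit the sequence index. Put $\varphi(Y)=\xi(Y)(Y_i-a_i)$ and $y_i=\varphi(Y)/\sqrt\eta$. By Lemma \ref{lem:cacc}, $y$ is bounded in $L^2_tH^1_x\cap L^{2+4/n}$ on $Q_{1/2}$. Moreover,
\[
(\partial_t-d_i\Delta)\varphi(Y)=\dv\sum_l(d_l-d_i)\partial_l\varphi\nabla Y_l-\sum_{l,k}d_l\partial_{lk}\varphi\,\nabla Y_l\cdot\nabla Y_k+\nabla\varphi\cdot F .
\]
The last two terms are $O(\eta)$ in $L^1$. The vector field is supported in $\{\frac12\le|Y|\le1\}$, a set of measure $O(\eta)$, so it is also $O(\eta)$ in $L^1$. By the Aubin-Lions-Simon lemma, $y\to\bar y$ in $L^2(Q_{1/2})$, and $\partial_t\bar y_i=d_i\Delta\bar y_i$.

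Take $a'=a+\sqrt\eta\,\bar y(0)$. By \eqref{eq:cal}, $|a'-a|\le C_0\sqrt\eta$. The set $\{|Y|\le\frac12\}$ contributes at most $(C\theta^2+o(1))\eta$ to $E(\theta,a')$. By Lemma \ref{lem:cacc}, its complement contributes $o(\eta)$. If $(C+1)\theta^2<\theta$, we reach a contradiction.

\medskip
{\bf Step II: Proof of (i).}
Let $z\in Q_{1/2}$ and $r_k=\theta^k/2$. If $\eps_1$ is small, induction with \eqref{eq:dec1}, starting from the centre $0$, gives centres $a_k=a_k(z)$ with
\[
\fint_{Q_{r_k}(z)}\Phi(\HH_{a_k}(Y))+r_k^2\lambda\le Cr_k\eta,\qquad|a_{k+1}-a_k|\le C\sqrt{r_k\eta}.
\]
The second bound keeps $|a_k|\le C\sqrt\eta\le a_0/2$. Since $Y$ is continuous, $a_k\to Y(z)$. Thus $|Y(z)|\le C\sqrt\eta$ and $|Y(z)-a_k(z)|\le C\sqrt{r_k\eta}$.

If $z,z'$ are at parabolic distance at most $r_k/2$, their cylinders of radius $r_k$ share a fixed fraction of their volume. Since $\HH_a+\HH_{a'}\ge C^{-1}|a-a'|^2$, we get $|a_k(z)-a_k(z')|\le C\sqrt{r_k\eta}$. This proves (i).

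\medskip
{\bf Step III: Decay of the excess for a fast reaction.}
Let $c$ be an equilibrium with $m(c)=1$, and put
\[
Y_i=\frac{2(u_i-c_i)}{\sqrt{c_i}},\qquad\HH(Y)=h(u|c),\qquad\mathbf n_i=\frac{2\nu_i}{\sqrt{c_i}},\qquad\mu=K(0,c).
\]
Then $|\mathbf n|\simeq1$, and \eqref{eq:Y} holds with $F=\mathbf nR$ and $\nabla\HH\cdot F=-KA^2$. Where $|Y|\le1$ we have $\frac12\le u_i/c_i\le\frac32$, and therefore
\begin{equation}\label{eq:near}
K\simeq\mu,\qquad A=-\tfrac14\mathbf n\cdot Y+O(|Y|^2),\qquad|F|\le C\mu .
\end{equation}
The Hessian of $\HH$ is $\operatorname{diag}(c_i/4u_i)$. With \eqref{eq:h} and $c_i\ge1$, this shows that $\HH$ is a $\Lambda'$-entropy, with $\Lambda'$ independent of $c$. By convexity, $|Y|\le C\HH$ for $|Y|\ge\frac12$.

We claim that there are $\theta\in(0,\frac14)$, $\eps''>0$, $\mu_*$ and $C_0$ with the following property. If $\fint_{Q_1}\Phi(h(u|c))\le\eta$, $0<\eta\le\eps''$ and $\mu\ge\mu_*$, then some equilibrium $c'$ satisfies
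\begin{equation}\label{eq:dec2}
|\sqrt{c'}-\sqrt c|\le C_0\sqrt\eta,\qquad\fint_{Q_\theta}\Phi\Big(\frac{h(u|c')}{m(c')}\Big)\le\theta\eta .
\end{equation}

Suppose that this fails along a sequence with $\eta\to0$ and $\mu\to\infty$. Put $y=Y/\sqrt\eta$ and $\hat y=\xi(Y)y$. Apply Lemma \ref{lem:cacc} with $\lambda=0$ and $\mathcal R=KA^2$. It shows that $\hat y$ is bounded in $L^2_tH^1_x\cap L^{2+4/n}$ on $Q_{1/2}$. Together with \eqref{eq:near}, it gives
\[
\|y-\hat y\|_{L^1(Q_{1/2})}\le C\sqrt\eta,\qquad\|\mathbf n\cdot\hat y\|_{L^1(Q_{1/2})}\le C\mu^{-1/2}+C\sqrt\eta .
\]
Let $\Pi$ be the orthogonal projection onto $\mathbf n^\perp$. Then $\Pi y-\hat y\to0$ in $L^1$. The reaction disappears from the projected equation
\[
\partial_t\Pi y=\Pi D\Delta y .
\]
By this equation, spatial mollifications of $\sqrt{\det g}\,\Pi y$ are precompact in $L^1_{\rm loc}$. By the $H^1$ bound on $\hat y$, mollification at scale $s$ changes this function by at most $Cs+o(1)$ in $L^1_{\rm loc}$. Hence $\hat y\to\bar y$ in $L^1_{\rm loc}$, and then in $L^2(Q_{1/2})$.

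We may assume $\Pi\to\bar\Pi$. The limit satisfies $\bar y=\bar\Pi\bar y$ and $\partial_t\bar y=\bar\Pi D\bar\Pi\Delta\bar y$. On the range of $\bar\Pi$, the matrix $\bar\Pi D\bar\Pi$ is symmetric with eigenvalues in $[\min d_i,\max d_i]$. So the system splits into heat equations, and \eqref{eq:cal} holds for $\bar y$. Set
\[
v=\Pi\bar y(0),\qquad c_i'=c_i\exp\Big(\frac{\sqrt\eta\,v_i}{2\sqrt{c_i}}\Big).
\]
Since $\mathbf n\cdot v=0$, $c'$ is an equilibrium. Its $Y$-coordinate is $Y'=\sqrt\eta\,(\bar y(0)+o(1))$. Hence the first inequality in \eqref{eq:dec2} holds, and $m(c')\to1$. We have $h(u|c')\le C|Y-Y'|^2$ for $|Y|\le\frac12$. For $|Y|\ge\frac12$,
\[
h(u|c')=\HH(Y)-\HH(Y')-\nabla\HH(Y')\cdot(Y-Y')\le2\HH(Y).
\]
As in Step I, the mean in \eqref{eq:dec2} is at most $(C\theta^2+o(1))\eta$. This is a contradiction when $C\theta^2<\theta$.

\medskip
{\bf Step IV: Proof of (ii).}
We may assume $\eta>0$. Let $z\in Q_{1/2}$, $r_k=\theta^k/2$ and $c^{(0)}=c$. We apply \eqref{eq:dec2} to $u/m(c^{(k)})$ on $Q_{r_k}(z)$, as long as
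\[
\mu_k:=r_k^2K(z,c^{(k)})/m(c^{(k)})\ge\mu_* .
\]
If $\eps_2$ is small, induction gives equilibria $c^{(k)}$ with
\begin{equation}\label{eq:ind}
\fint_{Q_{r_k}(z)}\Phi\Big(\frac{h(u|c^{(k)})}{m(c^{(k)})}\Big)\le Cr_k\eta,\qquad|\sqrt{c^{(k)}}-\sqrt c|\le C\sqrt\eta .
\end{equation}
In particular $m(c^{(k)})\simeq1$ and $K(z,c^{(k)})\simeq K(z,c)$. So there is a first index $k_*\ge0$ with $\mu_{k_*}<\mu_*$, and \eqref{eq:ind} holds for $k\le k_*$.

On $Q_{sr_{k_*}}(z)$, $0<s\le1$, we use the variables of Step III based at $c^{(k_*)}$. By \eqref{eq:near}, after rescaling we are in the situation of (i), with
\[
\lambda+\fint\Phi(\HH)\le C(s^2+s^{-n-2}\eta).
\]
Note that $Y$ and $\sqrt u$ are related by a uniformly bi-Lipschitz map where $|Y|\le1$. The choice $s=\eta^{1/(n+4)}$ gives
\[
|\sqrt{u(z)}-\sqrt{c^{(k_*)}}|\le C\eta^{1/(n+4)}.
\]
With \eqref{eq:ind}, this is the first assertion of (ii).

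Next take for $s$ a small fixed constant, and decrease $\eps_2$ if necessary. Then (i) gives
\[
\osc_{Q_\rho(z)}\sqrt u\le C(\rho/r_{k_*})^{1/2}\qquad\text{for }\rho\le sr_{k_*}/2 .
\]
The first assertion, applied on $Q_{r_k}(z)$ by means of \eqref{eq:ind}, gives
\[
\osc_{Q_{r_k/2}(z)}\sqrt u\le Cr_k^{1/(n+4)}\qquad\text{for }k\le k_* .
\]
For small $\rho$, use the former bound if $r_{k_*}\ge\sqrt\rho$. Otherwise use the latter, with $r_k\simeq\sqrt\rho$. In both cases $\osc_{Q_\rho(z)}\sqrt u\le C\rho^{1/(2n+8)}$. The proof of Theorem \ref{thm:eps} is complete. \qed

\section{Appendix}

\begin{lemma}
For $s,c>0$ and $h=h(s|c)$,
\begin{equation}\label{eq:h}
(\sqrt s-\sqrt c)^2\le h\le C(\sqrt s-\sqrt c)^2\ln\Big(e+\frac sc\Big),\qquad s\ln^2\frac sc\le Ch\ln\Big(e+\frac hc\Big).
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity let $c=1$. The first inequality follows from $h(s|1)-(\sqrt s-1)^2=2\sqrt s\,h(\sqrt s|1)$. The others follow by comparing both sides as $s\to0,1,\infty$.
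\end{proof}

\begin{lemma}\label{lem:approx}
The solutions $u^j$ of \eqref{eq:approx} are global, positive, classical for $t>0$, and bounded on bounded time intervals. There are $\tau>0$ and constants independent of $j$ such that $M^j\le C$ for $t\le4\tau$, and
\[
\sup_{t>0}\int_\Omega M^j\ln(2+M^j)+\int_0^\infty\!\!\int_\Omega\D^j\le C,\qquad\int_0^T\!\!\int_\Omega(M^j)^{1+2/n}\le C_T .
\]
A subsequence converges a.e.\ and in $L^1(\Omega\times(0,T))$ for every $T$.
\end{lemma}

\begin{proof}
The function $f^j$ is bounded and locally Lipschitz, and $f^j_i\ge-Cu_i$ on bounded sets. This gives global existence and positivity. The short-time bound follows by comparison with an ordinary differential equation. Integrating \eqref{eq:LE} gives the first estimate, and the parabolic Sobolev inequality for $\sqrt{M^j}$ gives the second.

For $\varphi\in C_c^\infty(\R^N)$, the functions $\varphi(u^j)$ are bounded in $L^2_tH^1_x$, and their time derivatives are bounded in $L^2_t(H^1_x)^*+L^1$. They are therefore precompact in $L^1$. By the $L^{1+2/n}$ bound, so is $u^j$. Compare \cite{F15}.
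\end{proof}

\begin{lemma}[See \cite{HMP,Lam,P10}]\label{lem:dual}
Let $d,d'>0$ and $J=(t_1,t_2)$ with $|J|\le T_0$. Define
\[
\mathcal T_{d,d'}g(t)=g(t)+(d-d')\Delta\int_{t_1}^te^{(t-s)d\Delta}g(s)\,ds .
\]
For $1<q<\infty$, this operator is bounded on $L^q(\Omega\times J)$, with norm depending only on $q,\Omega,d,d',T_0$. If $v$ and $g_i$ belong to $W^{2,1}_2$, satisfy the Neumann condition, and $(\partial_t-d\Delta)v\le\sum_i(\partial_t-d_i\Delta)g_i$, then
\[
v(t)\le e^{(t-t_1)d\Delta}\Big(v-\sum_ig_i\Big)(t_1)+\sum_i\mathcal T_{d,d_i}g_i(t).
\]
Equality in the hypothesis gives equality in the conclusion.
\end{lemma}

\begin{proof}
Boundedness is maximal $L^q$ regularity for the Neumann Laplacian. For the second statement, apply the comparison principle to $(\partial_t-d\Delta)(v-\sum_ig_i)\le\sum_i(d-d_i)\Delta g_i$.
\end{proof}

\begin{lemma}\label{lem:poin}
Let $\partial_tv=\dv X+Z$ in $Q_1$. Let $\phi\ge0$ be a fixed smooth function supported in $B_{1/8}$, normalized so that $\int\phi=1$, and put $b(t)=\int\phi\,v(t)$. Then
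\[
\osc_{(-1,1)}b+\int_{Q_1}|v-b(0)|\le C\int_{Q_1}(|\nabla v|+|X|+|Z|).
\]
\end{lemma}

\begin{proof}
We have $|b'|\le C\int_{B_1}(|X|+|Z|)$. Poincar\'e's inequality gives $\int_{B_1}|v-b(t)|\le C\int_{B_1}|\nabla v|$ on each time slice.
\end{proof}

\end{document}
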